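# Graphs of large girth beyond the 4/3 barrier, and new lower bounds for even cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all $k,n\ge2$ there is an $n$-vertex graph of girth greater than $2k$ with at least $\frac1{150}n^{1+4/(5k+4)}$ edges. The previous general lower bound, due to Lazebnik, Ustimenko and Woldar (1995), has exponent $1+2/(3k+O(1))$. Together with two companion constructions, this improves the exponent in the lower bound for $\mathrm{ex}(n,C_{2k})$ for every $k\ge8$.

We also improve the constant $4/3$ of Weiss, Margulis and Lubotzky–Phillips–Sarnak for the girth of regular graphs. For every prime power $q$ we construct $d$-regular graphs of girth at least $(\frac32-o(1))\log_{d-1}n$ when $d=q+1$, and at least $(\frac85-o(1))\log_{d-1}n$ when $d=q^3+1$. The constant $4/3$ is exceeded in every degree $d\ge3$.

## 1. Introduction

### Previous results

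Write $\mathcal C_{2k}=\{C_3,\dots,C_{2k}\}$. Bondy and Simonovits [4] proved that $\mathrm{ex}(n,C_{2k})=O(k\,n^{1+1/k})$. The coefficient was improved by Verstraëte [21], Pikhurko [17], Bukh and Jiang [5], and He [10], who obtained $O(\sqrt{k\log k})$ for large $n$.

The central question behind this work is whether the exponent $1+1/k$ is correct. Erdős's girth conjecture [7] asserts that it is, even for $\mathcal C_{2k}$. This is known for $k=2,3,5$, from generalized polygons (see [3]). For general $k$, the best lower bound has been that of Lazebnik, Ustimenko and Woldar [12]:
$$
\mathrm{ex}(n,C_{2k})\ \ge\ \mathrm{ex}(n,\mathcal C_{2k})=\Omega\big(n^{1+2/(3k-3+\epsilon)}\big), \tag{1}
$$
where $\epsilon=0$ for odd $k$ and $\epsilon=1$ for even $k$. Apart from $k=5$, the only improvement of this exponent that I know of is $\mathrm{ex}(n,C_{14})=\Omega(n^{9/8})$, due to Terlep and Williford [19].

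The same barrier appears in fixed degree. For $d\ge3$ let
$$
c(d)=\limsup \frac{\operatorname{girth}(X)}{\log_{d-1}|V(X)|},
$$
taken over $d$-regular graphs $X$ with $|V(X)|\to\infty$. The Moore bound gives $c(d)\le2$, and Erdős and Sachs [8] proved $c(d)\ge1$. The record has been $c(d)\ge4/3$. It was proved for $d=3$ by Weiss [22], for prime values of $d-1$ by Margulis [14] and Lubotzky, Phillips and Sarnak [13], and for all prime powers $d-1$ by Morgenstern [15] and in [12]. See [9] for a survey.

### New results

**Theorem 1.** *Let $q$ be a prime power and let $k\ge2$.*

*(a) There is a $(q^3+1)$-regular bipartite graph of girth at least $2k+2$ with at most $16(q^2+1)\,q^{\lceil 15k/4\rceil}$ vertices.*

*(b) If $k$ is even, there is a $(q+1)$-regular bipartite graph of girth at least $2k+2$ with at most $2(q^2+q+1)\,q^{\lfloor 4k/3\rfloor-2}$ vertices.*

When only $C_{2k}$ is forbidden, a separate elementary construction does better for small odd $k$.

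**Theorem 2.** *Let $q$ be a power of $2$ and let $k\ge3$ be odd. There is a $q$-regular $C_{2k}$-free bipartite graph with at most $2q^{\lfloor4k/3\rfloor-1}$ vertices.*

**Corollary 3.** *For all $k,n\ge2$,*
$$
\mathrm{ex}(n,C_{2k})\ \ge\ \mathrm{ex}(n,\mathcal C_{2k})\ \ge\ \tfrac1{150}\,n^{1+\frac4{5k+4}}.
$$
*More precisely, $\frac1{150}n^{1+1/\nu}$ is a lower bound*

- *for $\mathrm{ex}(n,\mathcal C_{2k})$, with $\nu=(\lceil15k/4\rceil+2)/3$;*
- *for $\mathrm{ex}(n,\mathcal C_{2k})$, with $\nu=\lfloor4k/3\rfloor$, if $k$ is even;*
- *for $\mathrm{ex}(n,C_{2k})$, with $\nu=\lfloor4k/3\rfloor-1$, if $k$ is odd.*

For $C_{2k}$ this recovers the best known exponents when $k\le7$, and improves them for every $k\ge8$. For $\mathcal C_{2k}$ it improves (1) for $k=8$ and every $k\ge10$. Some values of $\nu$ for $C_{2k}$ follow; smaller is better.

| $k$ | 8 | 9 | 10 | 11 | 12 | 20 | large |
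|---|---|---|---|---|---|---|---|
| from (1) | 11 | 12 | 14 | 15 | 17 | 29 | $3k/2+O(1)$ |
| new | 10 | 11 | 13 | 13 | $47/3$ | $77/3$ | $5k/4+O(1)$ |

**Corollary 4.** *For every prime power $q$,*
$$
c(q+1)\ge\tfrac32\qquad\text{and}\qquad c(q^3+1)\ge\tfrac85 .
$$
*Moreover, $c(d)>1.38$ for every $d\ge3$, and $\liminf_{d\to\infty}c(d)\ge8/5$.*

In particular, there are cubic graphs of girth at least $(\frac32-o(1))\log_2n$. The girth conjecture itself remains open.

### The method

As in [13, 14, 15], our graphs are quotients of a regular tree by congruence subgroups. Those papers use quaternion algebras. We use the unitary group of a division algebra of degree $m=3$ or $m=4$.

If $g\ne1$ lies in a division algebra, then the reduced norm of $g-1$ is nonzero. If $g$ is congruent to $1$ to high order, this norm has many zeros, so it has a pole of high order. In a unitary group of Witt index one, a single eigenvalue must account for the whole pole. This forces $g$ to move every vertex of the tree far. The resulting girth constant is $2m/(m+1)$, which equals $4/3$ in the quaternion case $m=2$.

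The trees are those of Bruhat and Tits [20]; we give a direct construction. Unitary groups of degree-three division algebras were used in [1, 2] to construct Ramanujan graphs of bidegree $(p+1,p^3+1)$. The cyclic algebra below was used by Cartwright and Steger [6] to construct lattices in $\mathrm{PGL}_m$.

We use basic facts about local fields and central simple algebras. We also use the following facts, valid in every characteristic.

- A nondegenerate Hermitian form over a field with a nontrivial involution is diagonalizable. Each nonzero isotropic vector belongs to a hyperbolic pair, and Witt's extension theorem holds [18, Chapter 7].
- A quadratic form in more than four variables over $\mathbb F_q((s))$ is isotropic [11].

## 2. Two regular trees

Let $K$ be a nonarchimedean local field with valuation $v:K^\times\twoheadrightarrow\mathbb Z$, ring of integers $\mathcal O$, and maximal ideal $\mathfrak p=\varpi\mathcal O$. Let $a\mapsto\bar a$ be a nontrivial involution preserving $v$. Assume that its fixed field $K_0$ has residue field $\mathbb F_q$. Write $\operatorname{Tr}a=a+\bar a$.

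Let $V=Ke\oplus W\oplus Kf$ carry a Hermitian form, linear in the first variable, with
$$
\langle e,e\rangle=\langle f,f\rangle=0,\qquad \langle e,f\rangle=1,\qquad W=\{e,f\}^\perp .
$$
We consider two cases.

- **(R)** $K/K_0$ is ramified, $W=K$, and $\langle w,w'\rangle=w\bar w'$. Put $\Delta=q$.
- **(U)** $K/K_0$ is unramified, $\varpi\in K_0$, $W=K^2$, and $\langle w,w'\rangle=w_1\bar w_1'+\varpi w_2\bar w_2'$. Put $\Delta=q^3$.

**Proposition 5.** *The unitary group $G=U(V)$ acts on a $(\Delta+1)$-regular tree $T$ with the following properties.*

1. *$G$ preserves each class of the bipartition and is transitive on it.*
2. *Every compact subgroup of $G$ fixes a vertex.*
3. *If $g\in G$ moves some vertex a distance $2\ell$, then $v(\operatorname{tr}g)\ge-\ell$ and $v(\det(g-1))\ge-\ell$.*

*Proof.* Put $Q(w)=\langle w,w\rangle$. In case (U) we have $v(Q(w))=\min\{2v(w_1),2v(w_2)+1\}$. Thus in both cases $Q(w)\ne0$ for $w\ne0$, and
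$$
2v(\langle w,w'\rangle)\ge v(Q(w))+v(Q(w')). \tag{2}
$$

**Step 1: an ultrametric.** Let $I$ be the set of nonzero isotropic vectors, and write $(x|y)=v(\langle x,y\rangle)$. Every vector in $I$ is a multiple of $e$ or of a unique element of
$$
Z=\{z\in I:\langle z,e\rangle=1\}=\{f+w+ae:\ \operatorname{Tr}a=-Q(w)\}.
$$
For $z,z'\in Z$ with coordinates $(w,a)$ and $(w',a')$,
$$
\langle z,z'\rangle=a+\bar a'+\langle w,w'\rangle,\qquad \operatorname{Tr}\langle z,z'\rangle=-Q(w-w'). \tag{3}
$$
If $w=w'$, then $\langle z,z'\rangle=a-a'$. Hence $\langle z,z'\rangle=0$ only if $z=z'$. It follows that non-proportional isotropic vectors are never orthogonal.

Equation (3) also gives $v(Q(w-w'))\ge(z|z')$. Combine this with (2) and the identity
$$
\langle z,z''\rangle=\langle z,z'\rangle+\langle z',z''\rangle+\langle w-w',w''-w'\rangle .
$$
We obtain $(z|z'')\ge\min\{(z|z'),(z'|z'')\}$. So for each $j\in\mathbb Z$, the *balls of level $j$*,
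$$
B_j(z)=\{z'\in Z:(z'|z)\ge j\},
$$
partition $Z$.

**Step 2: each ball of level $j$ contains exactly $\Delta$ balls of level $j+1$.** For $z\in Z$, the space $\{e,z\}^\perp$ is isometric to $e^\perp/Ke$, and hence to $W$. After a change of coordinates, it therefore suffices to treat $B_j(f)$. This ball consists of the points $(w,a)$ of $Z$ with $a\in\mathfrak p^j$.

Let $\mathfrak a_j=\operatorname{Tr}\mathfrak p^j$, a fractional ideal of $K_0$, and put
$$
W_j=\{w\in W:Q(w)\in\mathfrak a_j\},\qquad \mathfrak n_j=\mathfrak p^j\cap\ker\operatorname{Tr}.
$$
By (2), $W_j$ is an additive group. The map $(w,a)\mapsto w+W_{j+1}$ sends $B_j(f)$ onto $W_j/W_{j+1}$. By (3), it is constant on balls of level $j+1$.

Fix $w\in W_j$. Every ball of level $j+1$ lying over $w+W_{j+1}$ contains a point whose first coordinate is exactly $w$. Indeed, given $(w',a')$ in the ball, choose $c\in\mathfrak p^{j+1}$ with $\operatorname{Tr}c=-Q(w-w')$, and take $a=c-\bar a'-\langle w,w'\rangle$.

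The points of $B_j(f)$ with first coordinate $w$ are parametrized by a coset of $\mathfrak n_j$. Two of them lie in the same ball of level $j+1$ exactly when $a-a'\in\mathfrak n_{j+1}$. The required number is therefore
$$
[W_j:W_{j+1}]\,[\mathfrak n_j:\mathfrak n_{j+1}]
=\frac{[W_j:W_{j+1}]\,[\mathfrak p^j:\mathfrak p^{j+1}]}{[\mathfrak a_j:\mathfrak a_{j+1}]}.
$$
In case (U), $\mathfrak a_j=\mathfrak p^j\cap K_0$ and $W_j=\mathfrak p^{\lceil j/2\rceil}\oplus\mathfrak p^{\lfloor j/2\rfloor}$. The number is $q^2\cdot q^2/q=q^3$.

In case (R), if $\mathfrak a_j$ is the $r$-th power of the maximal ideal of $K_0$, then $W_j=\mathfrak p^r$. Hence $[W_j:W_{j+1}]=[\mathfrak a_j:\mathfrak a_{j+1}]$, and the number is $q$.

Let $T$ have the balls as vertices, with $B_j(z)$ joined to $B_{j+1}(z)$. Every ball has one parent and $\Delta$ children, and any two balls have a common ancestor. So $T$ is a $(\Delta+1)$-regular tree.

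**Step 3: the action.** For non-proportional $x,y\in I$, define $\phi_{x,y}:I\to\mathbb Z$ by
$$
\phi_{x,y}(z)=2\min\{(z|x),(z|y)\}-(x|y).
$$
This function is unchanged if we swap $x$ and $y$, multiply both by the same nonzero scalar, or multiply either by a unit. It satisfies $\phi(\lambda z)=\phi(z)+2v(\lambda)$.

For a ball $B=B_j(y)$, put $\phi_B=\phi_{\varpi^je,\,y}$. Then
$$
\phi_B(e)=-j,\qquad \phi_B(z)=2\min\{j,(z|y)\}-j\quad(z\in Z). \tag{4}
$$
So $\phi_B$ depends only on $B$, and it determines $B$. We identify $B$ with $\phi_B$.

For distinct $x,y\in Z$, with $c=(x|y)$, and for $i\ge0$, we claim that
$$
\phi_{\varpi^ix,\,y}=\phi_{B_{c+i}(y)}. \tag{5}
$$
The two sides agree at $e$. At $z\in Z$ we need
$$
\min\{i+(z|x),(z|y)\}=\min\{i+c,(z|y)\}.
$$
If $(z|y)>c$, then $(z|x)=c$ and the equality holds. Otherwise $(z|x)\ge(z|y)$, and both sides equal $(z|y)$. This proves (5).

By the definition of $\phi_B$, by (5), and by (5) with $x,y$ exchanged, the sequence $(\phi_{\varpi^ix,y})_{i\in\mathbb Z}$ is a path in $T$ for all non-proportional $x,y\in I$. Thus the vertices of $T$ are exactly the functions $\phi_{x,y}$, and its edges are exactly the pairs $\{\phi_{x,y},\phi_{\varpi x,y}\}$. Consequently $G$ acts on $T$ by
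$$
(g\phi)(z)=\phi(g^{-1}z),\qquad\text{that is,}\qquad g\phi_{x,y}=\phi_{gx,gy}.
$$

**Step 4: the three properties.** By (4), adjacent vertices differ by exactly $1$ at every point of $I$. The class of $\phi_{x,y}$ in the bipartition is therefore given by the parity of $(x|y)$, which $G$ preserves. Every vertex has a representative with $\langle x,y\rangle\in\{1,\varpi\}$. Witt's theorem now gives property 1.

By (5), every vertex equals $\phi_{x,y}$, where $x,y\in Z$ are any points in two different children of it. If $g$ is close to $1$, then $gx$ and $gy$ are unit multiples of points in those same children. So vertex stabilizers are open, and a compact subgroup has a finite orbit. It preserves the centre of the finite subtree spanned by this orbit. That centre is a vertex or an edge, and the bipartition is preserved. This gives property 2.

Finally, suppose that $\operatorname{dist}(\phi,g\phi)=2\ell$. Let $\chi_1$ be the factor of the characteristic polynomial of $g$ formed by the roots of negative valuation. The roots of an irreducible polynomial over $K$ have equal valuations, so $\chi_1$ has coefficients in $K$.

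For $z\in\ker\chi_1(g)$ we have $g^{-n}z\to0$. Since $g$ is unitary, $\ker\chi_1(g)$ is totally isotropic. By Step 1, $\deg\chi_1\le1$. If $\chi_1$ has a root $\lambda$, it has an eigenvector $z\in I$, and
$$
2|v(\lambda)|=|\phi(z)-(g\phi)(z)|\le2\ell .
$$
So at most one eigenvalue, counted with multiplicity, has negative valuation, and that valuation is at least $-\ell$. Property 3 follows. ∎

## 3. A division algebra and its unitary group

### 3.1 The algebra

Let $m\in\{3,4\}$ and $\mathbb L=\mathbb F_{q^m}$. Let $\mathrm N:\mathbb L\to\mathbb F_q$ be the norm. Consider the skew Laurent polynomial ring
$$
R=\mathbb L[\tau,\tau^{-1}],\qquad \tau a=a^q\tau\quad(a\in\mathbb L).
$$
The *width* of a nonzero Laurent polynomial is its highest exponent minus its lowest. The ring $R$ is a domain in which widths add under multiplication. Its units are the monomials $a\tau^j$ with $a\neq0$. By division with remainder, every right ideal is principal.

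Put
$$
t=\tau^m,\qquad A=\mathbb F_q[t,t^{-1}],\qquad E=\mathbb F_q(t),\qquad D=R\otimes_AE .
$$
The ring $R$ is free of rank $m^2$ over its centre $A$, and $D$ is a cyclic algebra of degree $m$ over $E$. Being a finite-dimensional domain, $D$ is a division algebra. It embeds in the skew Laurent series ring $\mathbb L((\tau))$. Let $\operatorname{ord}x$ be the lowest exponent in the expansion of $x$.

The rule $(a\tau^j)^*=\tau^{-j}a$ defines an anti-automorphism of order two of $R$ and of $D$. On $E$ it restricts to $\bar F(t)=F(1/t)$.

To compute reduced norms, let $\xi^m=t$. Let $C$ be the permutation matrix with $C_{i,i+1}=1$, where indices are taken modulo $m$. Define a representation $\rho$ of $D$ over $\mathbb L(\xi)$ by
$$
\rho(a)=\operatorname{diag}(a,a^q,\dots,a^{q^{m-1}}),\qquad \rho(\tau)=\xi C.
$$
The reduced norm and trace, which take values in $E$, are $\operatorname{Nrd}=\det\rho$ and $\operatorname{Trd}=\operatorname{tr}\rho$. The involution corresponds to transposition together with $\xi\mapsto\xi^{-1}$. Hence
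$$
\operatorname{Nrd}x^*=\overline{\operatorname{Nrd}x},\qquad \operatorname{Trd}x^*=\overline{\operatorname{Trd}x}.
$$
Expanding the determinant in powers of $\xi$ gives three more facts.

- **(N1)** If $x$ has lowest term $a\tau^j$, then $\operatorname{Nrd}x$ has lowest term $\pm\mathrm N(a)t^j$.
- **(N2)** If $0\ne x\in R$, then $\operatorname{Nrd}x\in A$, and its width in $t$ equals the width of $x$ in $\tau$.
- **(N3)** If $x=1+a\tau^j+\cdots$ with $j\ge1$, then $\operatorname{Nrd}x=1+O(t)$. If also $m\mid j$, then $\operatorname{Nrd}x=1+\operatorname{Tr}_{\mathbb L/\mathbb F_q}(a)\,t^{j/m}+\cdots$.

### 3.2 The unitary group

We choose an element $\eta\in R$ and an irreducible polynomial $P\in\mathbb F_q[t]$.

**For $m=3$**, take $\eta=1$ and $P=t-1$.

**For $m=4$**, put $\eta_c=c\tau-\tau^{-1}c$ for $c\in\mathbb L^\times$, so that $\eta_c^*=-\eta_c$. Write $c_i=c^{q^i}$. The nonzero entries of $\rho(\eta_c)$ are $c_i\xi$ in position $(i,i+1)$ and $-c_i\xi^{-1}$ in position $(i+1,i)$. Its determinant is a product of two $2\times2$ determinants:
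$$
\operatorname{Nrd}\eta_c=(c_0c_2)^2\big(1-\gamma(c)t\big)\big(1-\gamma(c)t^{-1}\big),
\qquad \gamma(c)=\frac{c_1c_3}{c_0c_2}=c^{(q-1)(q^2+1)}. \tag{6}
$$
Fix a generator $b$ of $\mathbb L^\times$. Then $\gamma=\gamma(b)$ has order $q+1$, so $\gamma^q=\gamma^{-1}\ne\gamma$. Take
$$
\eta=\eta_b,\qquad P=(t-\gamma)(t-\gamma^{-1}).
$$
The polynomial $P$ is irreducible over $\mathbb F_q$, and $\operatorname{Nrd}\eta\in A^\times P$.

In both cases, let $K$ be the completion of $E$ at $P$, with valuation $v$ and ring of integers $\mathcal O$. Since $\bar P\in A^\times P$, the involution extends to $K$. Let $K_0$ be its fixed field.

For $m=3$, the involution is trivial on the residue field $\mathbb F_q$, so $K/K_0$ is ramified. For $m=4$, it is nontrivial on the residue field $\mathbb F_{q^2}$, so $K/K_0$ is unramified. In both cases $K_0$ has residue field $\mathbb F_q$.

Put $R_P=R\otimes_A\mathcal O$ and $D_P=D\otimes_EK$. Extend $*$ to these rings, and define
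$$
G=\{g\in D_P^\times: g^*\eta g=\eta\}.
$$

**Lemma 6.** *There is an isomorphism $R_P\cong M_m(\mathcal O)$. Under it, $G$ is the unitary group of a Hermitian space of type (R) if $m=3$, and of type (U) if $m=4$.*

*Proof.* The algebra $\mathcal O'=\mathbb L\otimes_{\mathbb F_q}\mathcal O$ is a product of unramified extensions of $\mathcal O$. The unit $t$ is therefore the norm of some $c\in\mathcal O'^\times$. Let $\sigma$ be the automorphism of $\mathcal O'$ induced by the $q$-th power map on $\mathbb L$. Let $\mathbb L$ act on $\mathcal O'$ by multiplication, and let $\tau$ act as $c\sigma$. Since $(c\sigma)^m=t$, this gives an isomorphism
$$
R_P\ \cong\ \bigoplus_{j=0}^{m-1}\mathcal O'\sigma^j=\operatorname{End}_{\mathcal O}(\mathcal O')\cong M_m(\mathcal O).
$$
Under it, the reduced norm and trace become the determinant and trace.

By Skolem–Noether and Hilbert 90, there is an invertible Hermitian matrix $H$ with $x^*=H^{-1}\bar x^{\mathsf T}H$. The equation defining $G$ becomes $\bar g^{\mathsf T}(H\eta)g=H\eta$.

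For $m=3$, the form $H$ gives a quadratic form in six variables over $K_0$, so it is isotropic. Splitting off a hyperbolic plane and rescaling the form gives type (R).

For $m=4$, the matrix $J=(t-t^{-1})H\eta$ is Hermitian and has unitary group $G$. Both $*$ and conjugate transposition preserve $M_4(\mathcal O)$. So $H$ normalizes this ring, and $H\in K^\times\mathrm{GL}_4(\mathcal O)$. Thus $4\mid v(\det H)$. Since $v(\det\eta)=1$, the valuation $v(\det J)$ is odd.

Choose a uniformizer $\varpi\in K_0$. All units of $K_0$ are norms from $K$, so $J$ is equivalent to $\operatorname{diag}(1,1,1,\varpi)$ or $\operatorname{diag}(1,\varpi,\varpi,\varpi)$. Since $-1$ is a norm, two equal diagonal entries give a hyperbolic plane. Removing one such plane leaves $\operatorname{diag}(1,\varpi)$. This is type (U). ∎

Define
$$
\Gamma=G\cap R[1/P]^\times,\qquad G_0=G\cap R_P^\times .
$$
The group $G_0$ is compact. The next lemma controls the size of our graphs uniformly in $q$.

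**Lemma 7.** $G=\Gamma G_0$.

*Proof.* Let $g\in G$. Choose $i,n\ge0$ such that $P^nR_P\subseteq P^igR_P\subseteq R_P$. Since $R/P^nR=R_P/P^nR_P$, the right ideal $R\cap P^igR_P$ contains $P^n$ and generates $P^igR_P$. Write this ideal as $x_0R$. Then $x_0$ divides $P^n$. Setting $x=P^{-i}x_0$, we obtain
$$
x\in R[1/P]^\times,\qquad x=gu\quad\text{for some }u\in R_P^\times .
$$
Consider
$$
\eta'=x^*\eta x=u^*\eta u\in R[1/P]\cap R_P=R.
$$
The quotient $\operatorname{Nrd}\eta'/\operatorname{Nrd}\eta$ is a unit both in $A[1/P]$ and in $\mathcal O$, so it is a unit of $A$. By (N2), $\eta'$ has the same width as $\eta$. Its set of exponents is symmetric about $0$, since $\eta'^*=\pm\eta'$.

It suffices to find $\varepsilon\in R^\times$ with $\eta'=\varepsilon^*\eta\varepsilon$. Indeed, then $x\varepsilon^{-1}\in\Gamma$, and
$$
g=(x\varepsilon^{-1})(\varepsilon u^{-1})\in\Gamma G_0 .
$$

*Case $m=3$.* Here $\eta'=a\in\mathbb L^\times$, and $\mathrm N(a)=\operatorname{Nrd}u\cdot\overline{\operatorname{Nrd}u}$. Reducing modulo $P$ shows that $\mathrm N(a)$ is a square in $\mathbb F_q$. Hence $a$ is a square in $\mathbb L$. Take $\varepsilon$ to be a square root of $a$.

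*Case $m=4$.* Here $\eta'$ has width $2$ and $\eta'^*=-\eta'$. So $\eta'=\eta_c+a$, where $c\in\mathbb L^\times$, $a\in\mathbb L$ and $2a=0$.

We check that $a=0$ in characteristic $2$ as well. Put $s=P/t=t+t^{-1}+\beta$, where $\beta=\gamma+\gamma^{-1}\ne0$. Take a power $r$ of $2$ with $s^rx\in R$. Both $s^{2r}\eta'=(s^rx)^*\eta(s^rx)$ and $s^{2r}\eta_c$ have the form $w-w^*$ with $w\in R$. They therefore have constant term $0$. Their difference $s^{2r}a$ has constant term $\beta^{2r}a$, so $a=0$.

Thus $\eta'=\eta_c$. Comparing zeros in (6) shows that $\gamma(c)$ is either $\gamma=\gamma(b)$ or $\gamma^{-1}=\gamma(b^q)$. The kernel of $c\mapsto\gamma(c)$ consists of the $(q+1)$-th powers. Hence $c=b\alpha^{q+1}$ or $c=b^q\alpha^{q+1}$ for some $\alpha\in\mathbb L^\times$. For every $c'\in\mathbb L^\times$,
$$
\alpha\,\eta_{c'}\,\alpha=\eta_{c'\alpha^{q+1}},\qquad \tau\,\eta_{c'}\,\tau^{-1}=\eta_{c'^{\,q}} .
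$$
So we may take $\varepsilon=\alpha$ in the first case and $\varepsilon=\tau^{-1}\alpha$ in the second. ∎

## 4. Proof of Theorem 1

By Proposition 5 and Lemma 6, $G$ acts on a regular tree $T$. Its degree is $q+1$ if $m=3$, and $q^3+1$ if $m=4$. For $h\ge1$ define the normal subgroup
$$
\Gamma_h=\{g\in\Gamma:\operatorname{ord}(g-1)\ge h\}
$$
of $\Gamma$. Our graphs are the quotients $X_h=\Gamma_h\backslash T$.

For $g\in\Gamma$, the element $\operatorname{Nrd}g$ is a unit of $A[1/P]$. It thus has the form $ct^iP^j$ with $c\in\mathbb F_q^\times$. The equation $\operatorname{Nrd}g\cdot\overline{\operatorname{Nrd}g}=1$ forces $j=0$ and $c=\pm1$. Using also (N3), we have
$$
\operatorname{Nrd}g\in\pm t^{\mathbb Z}\quad(g\in\Gamma),\qquad \operatorname{Nrd}g=1\quad(g\in\Gamma_1). \tag{7}
$$

**Lemma 8 (displacement).** *Suppose that $1\ne g\in\Gamma_h$ moves a vertex of $T$ a distance $2\ell$, where $\ell\ge0$. Then $\ell\ge h$ if $m=4$, and $\ell\ge2h+1$ if $m=3$.*

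*Proof.* Let
$$
F=\operatorname{Nrd}(g-1)\in A[1/P].
$$
Since $D$ is a division algebra, $F\ne0$. Since $g^*=\eta g^{-1}\eta^{-1}$ and $\operatorname{Nrd}g=1$,
$$
\bar F=\operatorname{Nrd}(g^{-1}-1)=(-1)^mF .
$$
By (N1), $F$ vanishes to order at least $h$ at $t=0$. By the last identity, it does so at $t=\infty$ as well. Its only possible poles are the roots of $P$. A nonzero rational function has as many poles as zeros, so Proposition 5(3) gives
$$
2h\le -v(F)\deg P\le\ell\deg P. \tag{8}
$$
For $m=4$ we have $\deg P=2$, and we are done.

For $m=3$ we obtain $\ell\ge2h$. Suppose that $\ell=2h$, and let $\theta=\operatorname{Trd}g$. Then $\operatorname{Trd}g^{-1}=\bar\theta$, so the characteristic polynomial of $g$ is $Y^3-\theta Y^2+\bar\theta Y-1$. Hence $F=\theta-\bar\theta$.

By Proposition 5(3), $v(\theta)\ge-\ell$. Since $\overline{t-1}=-(t-1)/t$ and $\ell$ is even, the coefficients of $(t-1)^{-\ell}$ in $\theta$ and $\bar\theta$ agree. Thus $-v(F)<\ell=2h$, contradicting (8). ∎

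**Lemma 9 (size).** *On one class of the bipartition of $T$, the number of $\Gamma_h$-orbits is at most*
$$
\kappa_m\,q^{\,m(h-1)-\lfloor(h-1)/m\rfloor},\qquad\text{where}\quad \kappa_3=q^2+q+1,\quad \kappa_4=8(q^2+1).
$$

*Proof.* By Proposition 5(2), $G_0$ fixes a vertex $o$. By Proposition 5(1) and Lemma 7, the class of $o$ is $Go=\Gamma o$. The group $S=\Gamma\cap R^\times$ lies in $G_0$, so it fixes $o$. The number of orbits is therefore at most
$$
[\Gamma:S\Gamma_h]\le[\Gamma:S\Gamma_1]\,[\Gamma_1:\Gamma_h].
$$

Taking the lowest term defines a homomorphism $\Gamma\to R^\times$. It has kernel $\Gamma_1$ and is the identity on $S$. By (N1) and (7), its image lies in
$$
M=\{a\tau^j:\mathrm N(a)=\pm1\}.
$$
Hence $[\Gamma:S\Gamma_1]\le[M:S]$.

For $m=3$, the group $S$ contains all $\pm\tau^j$, so $[M:S]\le q^2+q+1$. For $m=4$, it contains all $a\tau^{4j}$ with $a^{q+1}=1$, so
$$
[M:S]\le4\cdot\frac{2(q^4-1)}{(q-1)(q+1)}=8(q^2+1).
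$$

For $j\ge1$, the map $1+a\tau^j+\cdots\mapsto a$ embeds $\Gamma_j/\Gamma_{j+1}$ in the additive group of $\mathbb L$, which has order $q^m$. When $m\mid j$, (N3) and (7) show that the image lies in the kernel of the trace, which has order $q^{m-1}$. Multiplying over $j=1,\dots,h-1$ completes the proof. ∎

*Proof of Theorem 1.* For (a), take $m=4$ and $h=k+1$. For (b), take $m=3$ and $h=k/2$.

The group $\Gamma_h$ preserves the bipartition of $T$. By Lemma 8, each of its nonidentity elements moves every vertex a distance at least $2k+2$. So $X_h$ is a simple regular bipartite graph of the same degree as $T$, and $T\to X_h$ is a covering. A cycle of length $L$ in $X_h$ lifts to a path of length $L$ whose endpoints lie in one orbit. Hence $L\ge2k+2$.

The two classes of a regular bipartite graph have equal size, so $|V(X_h)|$ is at most twice the bound in Lemma 9. In case (a), the exponent of $q$ there is $4k-\lfloor k/4\rfloor=\lceil15k/4\rceil$. In case (b), it is $\lceil8(h-1)/3\rceil=\lfloor4k/3\rfloor-2$. ∎

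For $k=2$, part (b) meets the Moore bound exactly. The first graph in the tower for $m=3$ is therefore the incidence graph of a projective plane of order $q$.

## 5. Proof of Theorem 2

This section is independent of Sections 2–4. Let $q$ be a power of $2$, let $k\ge3$ be odd, and put $r=\lfloor k/3\rfloor+1$. Define the groups
$$
\Lambda=\left\{\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\in \mathrm{SL}_2(\mathbb F_q[s]):\ \alpha\equiv\delta\equiv1,\ \gamma\equiv0\pmod s\right\}
$$
and
$$
H=\{g\in\Lambda:\ s^k\mid\gamma,\ \ s\mid\beta,\ \ s^r\mid\alpha-1\}.
$$
We can pass from $\Lambda$ to $H$ by setting coefficients to zero one at a time. First take those of $s,\dots,s^{k-1}$ in $\gamma$, then the constant term of $\beta$, and then those of $s,\dots,s^{r-1}$ in $\alpha$. At each stage, the next coefficient is a homomorphism from the current group to $(\mathbb F_q,+)$. Hence $[\Lambda:H]\le q^{k+r-1}$.

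Let $U$ and $U'$ be the subgroups consisting, respectively, of the matrices
$$
x(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad y(b)=\begin{pmatrix}1&0\\bs&1\end{pmatrix}\qquad(a,b\in\mathbb F_q).
$$
Form a bipartite graph with vertex classes $H\backslash\Lambda/U$ and $H\backslash\Lambda/U'$. Each coset $Hg$ is an edge joining $HgU$ to $HgU'$.

The constant term of $\beta$ and the coefficient of $s$ in $\gamma$ together define a homomorphism $\Lambda\to\mathbb F_q^2$. It vanishes on $H$ and sends $x(a)y(b)$ to $(a,b)$. So no conjugate of $H$ contains $x(a)y(b)$ unless $a=b=0$. The graph is therefore simple and $q$-regular. Each class has at most $q^{k+r-2}=q^{\lfloor4k/3\rfloor-1}$ vertices.

A cycle of length $2k$ would give a product
$$
w=x(a_1)y(b_1)\cdots x(a_k)y(b_k),\qquad a_i,b_i\ne0,
$$
that is conjugate to an element of $H$. The coefficient of $s$ in $x(a)y(b)$ is $\left(\begin{smallmatrix}ab&0\\b&0\end{smallmatrix}\right)$. Hence the coefficient of $s^k$ in $\operatorname{tr}w$ is $\prod_i a_ib_i\ne0$.

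On the other hand, an element of $H$ satisfies $\alpha\delta\equiv1\pmod{s^{k+1}}$. Write $\alpha=1+u$, where $s^r\mid u$. Since $3r\ge k+1$ and the characteristic is $2$,
$$
\alpha+\delta\equiv(1+u)+(1+u+u^2)=u^2\pmod{s^{k+1}}.
$$
A square in characteristic $2$ has no terms of odd degree. So the coefficient of $s^k$ in the trace is $0$, a contradiction. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* Let $\nu\ge2$ be one of the three stated values, and let $\Delta\ge8$ be a power of $8$. There is a graph avoiding the relevant cycles, with minimum degree at least $\Delta$ and at most $20\Delta^\nu$ vertices. To obtain it, apply Theorem 1(a) with $q^3=\Delta$, or Theorem 1(b) or Theorem 2 with $q=\Delta$.

Suppose that $n\ge20\cdot8^\nu$. Choose the largest such $\Delta$ with $20\Delta^\nu\le n$. Disjoint copies of the graph cover at least half of $n$ given vertices. They have at least
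$$
\frac{n\Delta}4\ \ge\ \frac n{32}\Big(\frac n{20}\Big)^{1/\nu}\ \ge\ \frac1{150}\,n^{1+1/\nu}
$$
edges. If $n<20\cdot8^\nu$, then $n^{1/\nu}<36$, and a tree has enough edges.

The first assertion follows because
$$
\frac{\lceil15k/4\rceil+2}3\le\frac{15k+11}{12}<\frac{5k+4}4 . \qquad∎
$$

*Proof of Corollary 4.* Fix $q$ and let $k\to\infty$. In Theorem 1(b), $\log_q|V|\le4k/3+O(1)$. In Theorem 1(a), $\log_{q^3}|V|\le5k/4+O(1)$. The girth exceeds $2k$, so $c(q+1)\ge3/2$ and $c(q^3+1)\ge8/5$.

Deleting perfect matchings from a regular bipartite graph gives spanning regular subgraphs of every smaller degree, and does not decrease the girth. Hence
$$
c(d)\ge\frac32\cdot\frac{\log(d-1)}{\log q}\quad(q\ge d-1),
\qquad
c(d)\ge\frac85\cdot\frac{\log(d-1)}{\log q^3}\quad(q^3\ge d-1).
$$
In the second inequality, choose $q$ to be a power of $2$ with $d-1\le q^3<8(d-1)$. This gives $\liminf c(d)\ge8/5$.

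For every integer $x\ge10$, there is a prime power in $[x,6x/5]$. For $x\ge25$ this follows from Nagura's theorem [16] that the interval contains a prime. For smaller $x$, use $11,13,16,17,19,23,25$. So for $d-1\ge10$,
$$
c(d)\ge\frac32\cdot\frac{\log10}{\log12}>1.38 .
$$
Among $2,\dots,9$, only $6$ is not a prime power, and $c(7)\ge\frac32\log6/\log7>1.38$. ∎

**Remark.** The constant $2m/(m+1)$ tends to the Moore value $2$ as $m\to\infty$. However, a nondegenerate Hermitian form of dimension at least five over a nonarchimedean local field has Witt index at least two. Its building is then no longer a tree, so this construction stops at $m=4$.
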